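\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\p}{\partial}
\newcommand{\D}{\mathbb D}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cu}{\operatorname{curl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\om}{\omega}
\newcommand{\ka}{\kappa}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\K}{\mathcal K}
\newcommand{\N}{\mathcal N}
\newcommand{\ls}{\lesssim}

\begin{document}

\title[Free-boundary Navier--Stokes equations with bounded vorticity]{Uniform regularity and inviscid limit for free-boundary Navier--Stokes equations with surface tension and bounded vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}
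\maketitle

\begin{abstract}
We consider a two-dimensional viscous drop with surface tension and prove estimates, uniform in the viscosity, in which the vorticity is only bounded. No derivative of the vorticity, normal or co-normal, is assumed to be uniformly bounded, and the limiting velocity need not be Lipschitz. For well-prepared data the viscous solution stays smooth on every compact subinterval of the lifespan of the limiting Euler flow, which is of Yudovich type, and converges to it at an algebraic rate. The vorticity converges strongly and there is no anomalous dissipation of enstrophy. The main tool is a multiplier for the twice time-differentiated equations which removes the rotational part of the velocity gradient from the top order of the energy estimate.
\end{abstract}

\tableofcontents

\section{Introduction}

Incompressible flows with a free surface have a long history, both with and without viscosity. For the Navier--Stokes equations, local solvability was proved by Beale \cite{Be} and, with surface tension, by Allain \cite{Al}, Solonnikov \cite{So} and Tani \cite{Ta}. For the Euler equations we refer to Wu \cite{Wu}, Lindblad \cite{Li}, Coutand and Shkoller \cite{CS}, and Shatah and Zeng \cite{SZ}. Without surface tension, the sharp Sobolev threshold was reached by Ifrim, Pineau, Tataru and Taylor \cite{IPTT}.

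The passage from the viscous to the inviscid model was justified by Masmoudi and Rousset \cite{MR}, using co-normal Sobolev spaces. Elgindi and Lee \cite{EL} included surface tension, and Wang and Xin \cite{WX} obtained bounds which are also uniform in the surface tension. See \cite{MWX} for compressible fluids and \cite{FW} for convergence rates. In these works the surface is a graph and the time interval is short. Moreover, the vorticity has several co-normal derivatives which are bounded independently of the viscosity.

In two dimensions and without a free surface, no such regularity is needed. Bounded vorticity determines a unique Euler flow by Yudovich's theorem \cite{Yu}, and this flow is the inviscid limit \cite{CW,Ch}. The vorticity converges strongly \cite{CDE}, and slip walls can be allowed \cite{CMR}. The class is natural for a free surface as well. The viscous boundary layer carries vorticity of size one, steady capillary waves with discontinuous vorticity exist \cite{MM}, and the vorticity gradient of smooth flows can grow double exponentially during their lifespan \cite{HLY}.

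In this paper we prove uniform regularity and the inviscid limit in the Yudovich class for a two-dimensional drop of arbitrary smooth shape. The result holds up to any time before the breakdown of the Euler flow.

\subsection{The free-boundary Navier--Stokes equations}
The fluid occupies a bounded simply connected domain $\Omega=\Omega_t\subset\mathbb R^2$ with boundary $\Gamma=\Gamma_t$. Let $n$ be the outer normal, $\tau=n^\perp$ the counterclockwise tangent, $s$ the arclength and $\ka$ the curvature, so that $\p_sn=\ka\tau$. A dot denotes $D_t=\p_t+u\cdot\nabla$, and $\D u$ is the symmetric gradient. The system is
\begin{gather}
\dot u+\nabla p=\nu\Delta u,\qquad \dv u=0\qquad\text{in }\Omega_t,\label{ns}\\
\Gamma_t\text{ moves with normal velocity }U=u\cdot n,\label{kin}\\
(-p\,\mathrm{Id}+2\nu\D u)\,n=-\ka n+\nu g\tau\qquad\text{on }\Gamma_t.\label{stress}
\end{gather}
The density and the surface tension are normalized to one. Uniform gravity is removed by passing to a falling frame. Our theorems concern $g=0$; the tangential stress $g$ is only used to construct initial data. For $\nu=0$ we obtain the Euler equations with $p=\ka$ on $\Gamma$.

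We write $f_\tau=f\cdot\tau$ and
\[
\om=\cu u,\qquad e=\tau\cdot\p_su,\qquad m=n\cdot\p_su,\qquad y=\dot u\cdot n .
\]
For $\nu>0$ the system gives $\Delta u=\nabla^\perp\om$ and
\begin{equation}\label{vort}
\dot\om=\nu\Delta\om\ \text{ in }\Omega,\qquad \om=g-2m\ \text{ and }\ p=\ka-2\nu e\ \text{ on }\Gamma .
\end{equation}

\subsection{Parametrization of the surface}
Let $\Gamma_*$ be a smooth closed curve with arclength $\al\in\mathbb T$, curvature $\ka_*$ and signed distance $d_*$. Put $r=d_*+\ka_*d_*^2/2$. Then $x=\Theta(\al,r)$, $|r|<r_0$, are area-preserving coordinates near $\Gamma_*$. We call them a \emph{collar}. A solution \emph{lies in the collar} if $\Gamma_t$ is the curve $\gamma=\Theta(\al,h(t,\al))$ with $|h|\le r_0/8$. Every $C^2$ embedded curve has a collar in which $|h|\le r_0/20$.

If $u=\nabla^\perp\Psi$, particles move by $\dot\al=\Psi_r$ and $\dot r=-\Psi_\al$. Let $V=\dot\al|_\Gamma$. Differentiating $r=h(t,\al)$ once and twice along a boundary particle gives
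\begin{equation}\label{htt}
h_t=|\gamma_\al|U=-\p_\al[\Psi(\al,h)],\qquad
h_{tt}+2Vh_{t\al}+V^2h_{\al\al}=|\gamma_\al|\,y+\Upsilon(\al,h,h_\al,h_t,V),
\end{equation}
where $\Upsilon$ is a smooth function determined by the collar.

\subsection{Functional framework and notations}
We write $\|\cdot\|_\sigma$ for the norm of $H^\sigma(\Omega)$, with $\|\cdot\|=\|\cdot\|_0$. We write $|\cdot|_\sigma$ for the norm of $H^\sigma(\Gamma)$ or $H^\sigma(\mathbb T)$. A \emph{state} is a pair $(\Omega,u)$ with $\dv u=0$. It is determined by $\Gamma$, $U$ and $\om$. The distance between two states is
\[
d=\|u1_\Omega-\tilde u1_{\tilde\Omega}\|_{L^2(\mathbb R^2)}+\inf\|\gamma-\tilde\gamma\|_{C^1},
\]
with the infimum taken over constant speed parametrizations. Inside a collar we replace the last term by $|h-\tilde h|_1$. For curves bounded in $H^{8/3}$, each version is bounded by a power of the other.

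\begin{definition}
A state is a \emph{Yudovich state} if $\om\in L^\infty$, and $\ka\in H^\sigma$, $U\in H^{\sigma+1/2}$ for every $\sigma<2$. A \emph{Yudovich solution} on $[0,T]$ is a solution of the Euler equations, with $p\in L^\infty_tH^1$ and embedded surface, for which each of these norms is bounded in time.
\end{definition}

In particular, a smooth curve, a smooth normal velocity of mean zero and an arbitrary bounded vorticity form a Yudovich state. Vortex patches may meet the surface. For a viscous solution we put
\begin{align*}
K(t)&=\|\om\|_{L^\infty}+|\ka|_{2/3}+|U|_{5/3}+|y|_{2/3},\\
I(t)&=\|\ddot u\|+|y|_1+|\ka|_1+|U|_{7/4}+\sqrt\nu\|\nabla\om\|+\nu\|\Delta\om\| .
\end{align*}

\begin{definition}\label{wp}
A family of smooth compatible data $(\Omega_0^\nu,u_0^\nu)$ (see Proposition \ref{local}) is \emph{well prepared} for a Yudovich state if, as $\nu\to0$:
\begin{itemize}
\item its distance to that state is $O(\nu^c)$ for some $c>0$;
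\item $K(0)=O(1)$;
\item $I(0)=O(\nu^{-\theta})$ for every $\theta>0$.
\end{itemize}
\end{definition}

As in \cite{EL}, time derivatives at $t=0$ are computed from the equations. Derivatives of $\om$ appear with one factor $\sqrt\nu$ each, so the vorticity may vary by an amount of order one over the viscous length.

\subsection{Main results}

\begin{theorem}[Uniform regularity]\label{T1}
Let $(\Omega_0,u_0)$ be a Yudovich state.

\textup{(i)} There is a family which is well prepared for it, with $g=0$, and whose vorticities converge to $\om_0$ in $L^2$.

\textup{(ii)} There is $T^*\in(0,\infty]$, depending only on $(\Omega_0,u_0)$, with the following property. For every well-prepared family, every $T<T^*$ and all small $\nu$, the solution of \eqref{ns}--\eqref{stress} with $g=0$ is smooth on $[0,T]$, and
\[
\sup_{[0,T]}K\le C,\qquad \sup_{[0,T]}\|\nabla u^\nu\|_{L^\infty}\le C\log\frac1\nu,\qquad \sup_{[0,T]}I\le C_\theta\nu^{-\theta}\quad\text{for every }\theta>0 .
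\]
The constants do not depend on $\nu$.
\end{theorem}

\begin{theorem}[Inviscid limit]\label{T2}
The Euler equations have a unique Yudovich solution $(\Omega_t,u)$ with data $(\Omega_0,u_0)$, and $T^*$ is its maximal time of existence. In the setting of Theorem \ref{T1}\,\textup{(ii)} there is $c>0$ such that
\[
\sup_{[0,T]}d\big((\Omega^\nu_t,u^\nu),(\Omega_t,u)\big)\le C\nu^c .
\]
If in addition $\om_0^\nu\to\om_0$ in $L^2$, then for all $t\le T$ and $q<\infty$,
\[
\om^\nu(t)1_{\Omega^\nu_t}\to\om(t)1_{\Omega_t}\ \text{ in }L^q(\mathbb R^2),\qquad \nu\int_0^T\|\nabla\om^\nu\|^2dt\to0 .
\]
Finally, there is an absolute constant $\sigma_*<2$ such that, if $T^*<\infty$, then $|\ka|_{\sigma_*}+|U|_{\sigma_*+1/2}+1/\operatorname{reach}(\Gamma_t)$ is unbounded as $t\to T^*$.
\end{theorem}

\begin{remark}
The results are two-dimensional. We do not treat ill-prepared data, and the exponent $c$ is not optimized. As in \cite{MR,EL}, the Euler solution is produced by the viscous estimates; no inviscid well-posedness theorem is used.
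\end{remark}

\subsection{Scheme of the proof}

\subsubsection{Material derivatives}
We never differentiate $\om$ in space without paying a factor $\sqrt\nu$. The surface is estimated through two material derivatives, with an energy of the form $E\approx\|\ddot u\|^2+|\p_sy|_0^2$. The usual estimate is $E'\ls\|\nabla u\|_{L^\infty}E+\cdots$. Since $\|\nabla u\|_{L^\infty}$ may be of size $\log(1/\nu)$, it loses a power of $\nu$. There are also terms with a tangential derivative of $\nabla u$ on $\Gamma$.

\subsubsection{The multiplier}
Let $v$ be the part of $u$ which is tangent to $\Gamma$ and carries the vorticity. We test the twice differentiated equation with a divergence-free version of
\[
\ddot u-5\,v\cdot\nabla\dot u .
\]
All top-order terms containing $\nabla v$ then cancel, both in $\Omega$ and on $\Gamma$. This gives $E\le C_\theta\nu^{-\theta}$ for every $\theta>0$, as long as a lower norm of the surface is bounded.

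The number $5$ has a heuristic explanation, which the proof does not use. A capillary wave packet has intrinsic frequency $\varpi=|k|^{3/2}$, and its contribution to $E$ is $\varpi^5$ times its action. In a slowly varying current the nearly conserved quantities are the action and the absolute frequency $\varpi+v_\tau k$ \cite{BG}. The multiplier corresponds to the linear term in $(\varpi+v_\tau k)^5$.

\subsubsection{Vorticity estimates}
The viscous terms created by the multiplier are controlled by three energy estimates for the vorticity. The last one needs half an additional derivative of $\p_sy$, which we get from a virial identity.

\subsubsection{Stability and passage to the limit}
We compare two solutions in the energy norm. The roughness of $\nabla u$ on $\Gamma$ again produces a derivative loss, which is removed by a paraproduct correction. Solutions with viscosities $2^{-j}$ and $2^{-j-1}$ then differ by a fixed power of $2^{-j}$. Interpolating with the bound on $E$ controls the lower norm uniformly in $j$.

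\subsection{Comparison with earlier work}
In \cite{EL} the velocity has $m\ge6$ co-normal derivatives and the vorticity has at least $m-2$. One step of that proof is a uniform Lipschitz bound. No such bound is possible here, because the limit is in general only log-Lipschitz. We keep the observation of \cite{EL} that a time derivative is worth $3/2$ derivatives on the surface.

Energies built from material derivatives appear in \cite{Sch,CS,SZ,JL}, always for Lipschitz velocities. The inviscid theories in \cite{KTVW,IPTT} require more than one derivative of the vorticity in $L^2$, and \cite{Wan} treats constant vorticity.

Several other ideas are borrowed. The second estimate in Lemma \ref{Lvort} is of the type used by Hoff \cite{Ho}. Summing over a dyadic family of regularized solutions goes back to Bona and Smith \cite{BS}, and was used for free boundaries in \cite{IPTT}. The correction in Section \ref{Sstab} is related to Alinhac's good unknown, as used in \cite{MR}, and to the compensation field of Fischer and Hensel \cite{FH}. We have not found the multiplier of Lemma \ref{Lmult} in the literature.

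\section{Basic propositions}

\subsection{Fixed viscosity}
For smooth data, \eqref{ns}, \eqref{kin} and the normal component of \eqref{stress} determine all time derivatives of the solution at $t=0$. We call the data and $g=g(t,\al)$ \emph{compatible} if $\om+2m-g$, computed in this way, vanishes to infinite order at $t=0$. We quote the classical parabolic theory in the following form.

\begin{proposition}[\cite{So,Sh,PS}]\label{local}
Let $\nu>0$. Smooth compatible data and a smooth $g$ give a unique solution which is smooth up to $t=0$. It can be continued as long as it lies in the collar and $\|u\|_{13/6}+|h|_3$ is bounded.
\end{proposition}

The stress $g$ is an inhomogeneous boundary term in the linearized problem. For the continuation statement, note that $H^{13/6}(\Omega)\times H^3(\mathbb T)$ embeds compactly into the trace space $W_p^{2-2/p}\times W_p^{3-2/p}$ of the $L^p$ theory when $p=9/2$.

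\subsection{Standing assumptions}
Fix a collar, $M\ge1$ and a small $\theta>0$. Put
\[
L=\log(1/\nu),\qquad \Lambda=\nu^{-\theta},\qquad \K[h]=|h|_{8/3}+|h_t|_{5/3}+|h_{tt}|_{2/3}.
\]
Until the end of Section \ref{Senergy} we consider a smooth solution on $[0,T]$, $T\le1$, lying in the collar, such that
\begin{equation}\label{A}
\begin{gathered}
\sup_{[0,T]}\K[h]\le M,\qquad \|\om(0)\|_{L^\infty}\le M,\qquad \|g\|_{L^\infty}\le M,\\
\sup_{[0,T]}\big(|g_t|_0+|g_\al|_0\big)\le\Lambda,\qquad \|g\|_{C^2_{t,\al}}\le\nu^{-1/4}.
\end{gathered}
\end{equation}
Constants $C$, and those implicit in $\ls$, depend only on $M$ and the collar. The letter $N$ denotes absolute constants, which may increase from line to line. We take $\theta$ so small that $N\theta<1/100$ for each of them. Then we take $\nu$ so small that $L$, and all constants depending on $M$ and $\theta$, are at most $\Lambda$.

\subsection{Elliptic estimates}
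The curve $\Gamma$ is bounded in $H^{8/3}\subset C^{2,1/6}$. We use the following standard facts; see \cite{CSh} for domains of Sobolev class. Let $\vartheta$ be a unit vector field on $\Gamma$, bounded in $H^{5/3}$. For $0\le\sigma\le7/6$,
\begin{equation}\label{dc}
\|f\|_{\sigma+1}\ls\|\dv f\|_\sigma+\|\cu f\|_\sigma+|f\cdot\vartheta|_{\sigma+1/2}+\|f\| .
\end{equation}
The last term can be dropped if $\vartheta=n$. Applying \eqref{dc} to the first row of a traceless symmetric matrix field $\Sigma$, with $\vartheta=(-2n_1n_2,n_1^2-n_2^2)$, gives
\begin{equation}\label{dc2}
\|\Sigma\|_2\ls\|\dv\Sigma\|_1+|n\cdot\Sigma\tau|_{3/2}+\|\Sigma\| .
\end{equation}
We also use Korn's inequality, $H^\sigma$ regularity for the Dirichlet problem for $1\le\sigma\le2$, and the trace inequalities
\[
|f|_0^2\ls\|f\|\,\|f\|_1,\qquad |f\cdot n|_{-1/2}\ls\|f\|+\|\dv f\| .
\]
For harmonic $G$, the norms $|\p_nG|_0$ and $|\p_sG|_0$ are comparable. Functions in $H^{2/3}(\Gamma)$ or $C^{3/4}(\Gamma)$ are multipliers on $H^\sigma(\Gamma)$ for $|\sigma|\le2/3$. The vectors $n,\tau$ are multipliers for $|\sigma|\le5/3$.

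The Dirichlet Laplacian satisfies $\|\nabla^2\Delta_D^{-1}f\|_{L^q}\ls q\|f\|_{L^q}$ for $q\ge2$ \cite{Yu}. Interpolating between $L^L$ and $C^{1/6}$ gives
\begin{equation}\label{log}
\|f\|_{L^q}\ls q^k\ \text{ for all }q\ge2\ \text{ and }\ \|f\|_{C^{1/6}}\le\nu^{-C}\quad\Longrightarrow\quad\|f\|_{L^\infty}\ls L^k .
\end{equation}

\subsection{Decomposition of the velocity}
Let $\phi$ be harmonic with $\p_n\phi=U$, and put
\[
v=u-\nabla\phi=\nabla^\perp\Delta_D^{-1}\om,\qquad A=\nabla u=(\p_ju_i)_{ij},\qquad S=\nabla^2\phi,\qquad e^\circ=\tau\cdot S\tau .
\]
Then $v\cdot n=0$ and $e=\p_sv_\tau+e^\circ$.

\begin{lemma}\label{Lbasic}
We have $\|A\|_{L^q}\ls q$ for $q\ge2$, and
\[
K+\|u\|_{C^{7/8}}+\|v\|_{C^{7/8}}+\|\nabla\phi\|_{13/6}+\|S\|_{L^\infty}+|m|_{2/3}\ls1 .
\]
\end{lemma}

\begin{proof}
The bounds on $\ka$ and $U$ follow from \eqref{A}, and the bound on $\nabla\phi$ from \eqref{dc}. The energy identity is
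\[
\frac d{dt}\Big(\frac12\|u\|^2+\operatorname{length}\Gamma\Big)+2\nu\|\D u\|^2=\nu\int_\Gamma gu_\tau .
\]
With Korn's inequality it gives $\|u\|\ls1$. Hence
\[
\|u\|_{L^\infty}\ls\|u\|^{1/3}\|u\|_{W^{1,4}}^{2/3}\ls(1+\|\om\|_{L^\infty})^{2/3}.
\]
Since $m=U_s-\ka u_\tau$, the maximum principle for \eqref{vort} gives $\sup|\om|\ls(1+\sup|\om|)^{2/3}$. So $\om$ is bounded. The bounds on $A,u,v,m$ follow, and the bound on $y$ comes from \eqref{htt}.
\end{proof}

\section{Equations of $(D_t^2u,D_t^2\kappa)$}

We set
\[
a=\dot u,\qquad b=\ddot u,\qquad X=\dot\ka,\qquad Y=y_s-2em .
\]

\begin{lemma}
In $\Omega$,
\begin{equation}\label{divs}
\dv a=\tr A^2,\qquad \cu a=\dot\om,\qquad \dv b=3\dv(Aa),\qquad \ddot\om=\cu b+O(|A||\nabla a|).
\end{equation}
On $\Gamma$,
\begin{gather}
X=-m_s-e\ka=-U_{ss}+u_\tau\ka_s-\ka^2U,\label{X}\\
\dot e=\p_sa_\tau+\ka y+m^2-e^2,\qquad \dot m=Y-\ka a_\tau,\qquad \dot y=b\cdot n-ma_\tau,\label{dots}\\
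\dot X=-Y_s-2eX+\pi,\qquad \pi:=\ka_sa_\tau-\ka^2y-\ka m^2 .\label{Xdot}
\end{gather}
\end{lemma}

\begin{proof}
For a vector field $f$ we have $D_t\nabla f=\nabla\dot f-(\nabla f)A$. Together with $\tr A^3=0$ and $\tr(A\nabla a)=\dv(Aa)$, this gives \eqref{divs}. On $\Gamma$,
\[
\dot\tau=mn,\qquad \dot n=-m\tau,\qquad D_t\p_s=\p_sD_t-e\p_s,\qquad D_t\,ds=e\,ds .
\]
Apply $D_t$ to $\p_sn=\ka\tau$, and use $m=U_s-\ka u_\tau$ and $e=\p_su_\tau+\ka U$. This gives \eqref{X}.

Let $e_1=\tau\cdot\p_sa=\p_sa_\tau+\ka y$ and $m_1=n\cdot\p_sa=y_s-\ka a_\tau$. Applying $D_t$ to $\p_su=e\tau+mn$ gives $\dot e=e_1+m^2-e^2$ and $\dot m=m_1-2em$. This proves \eqref{dots}. Differentiating \eqref{X} gives
\begin{equation}\label{Xdot2}
\dot X=-\p_s\dot m-2eX-\ka(e_1+m^2),
\end{equation}
which is \eqref{Xdot}.
\end{proof}

\begin{proposition}
For every divergence-free $w\in H^1(\Omega)$,
\begin{equation}\label{W}
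\int_\Omega(\dot b+2A^Tb)\cdot w+2\nu\int_\Omega\D b:\nabla w+\int_\Gamma\dot X\,w\cdot n=\mathcal R(w),
\end{equation}
where
\begin{equation}\label{R}
\begin{split}
|\mathcal R(w)|\ls{}&\int_\Omega\big(|A||\nabla\dot p+b|+|\nabla p||\nabla a|\big)|w|+\nu\int_\Omega\big(|A||\nabla a|+|A|^3\big)|\nabla w|\\
&+\nu\int_\Gamma\big((|A|+|g|)|\nabla a|+|A|^3+|A||\dot g|+|\ddot g|\big)|w| .
\end{split}
\end{equation}
\end{proposition}

\begin{proof}
For every vector field $w$,
\[
\int_\Omega a\cdot w+2\nu\int_\Omega\D u:\nabla w-\int_\Omega p\dv w+\int_\Gamma\tau\cdot\p_sw=\nu\int_\Gamma gw_\tau .
\]
Extend $w$ in time by $\dot w=0$. Differentiate twice, and evaluate at the time at which $\dv w=0$. The viscous term and the right-hand side give $2\nu\int\D b:\nabla w$ and terms covered by \eqref{R}. Since $A^2$ is a multiple of the identity, the pressure term gives
\[
2\int_\Omega\dot p\,\tr(\nabla w\,A)+\int_\Omega p\,\tr(\nabla w\nabla a)
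=2\int_\Omega\dot p\,\dv(Aw)+\int_\Omega p\,\dv\big((\nabla a)w-w\dv a\big).
\]
Integrate by parts. The interior terms are $2\int b\cdot Aw$ and terms covered by \eqref{R}. With $w_n=w\cdot n$, the boundary terms are
\[
\int_\Gamma2\dot p\,(mw_\tau-ew_n)+p\,(m_1w_\tau-e_1w_n).
\]
The surface tension term gives
\[
\int_\Gamma(\dot mn-m^2\tau)\cdot\p_sw=-\int_\Gamma(\p_s\dot m+\ka m^2)w_n+(\ka\dot m-2mm_s)w_\tau .
\]
Now insert $p=\ka-2\nu e$ and $\dot p=X-2\nu\dot e$. The terms containing $\nu$ are covered by \eqref{R}. In the remaining terms, the coefficient of $w_\tau$ is
\[
2m(X+m_s)+\ka(m_1-\dot m)=0 .
\]
The coefficient of $w_n$ is $\dot X$, by \eqref{Xdot2}.
\end{proof}

\section{Pressure estimates}

Define
\begin{gather*}
E=1+\|b\|^2+|Y|_0^2,\qquad D=\nu\|b\|_1^2,\qquad P=\nu\|\nabla\om\|^2,\qquad Q=\|\dot\om\|^2,\\
\N(t)=\sup_{[0,t]}(E+P+Q)+\int_0^t\big(D+\nu\|a\|_2^2\big).
\end{gather*}
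In addition to \eqref{A}, we assume until the proof of Proposition \ref{Papriori} that
\begin{equation}\label{boot}
I(0)\le\Lambda,\qquad \N(T)\le\nu^{-1/100}.
\end{equation}
The letter $\Phi$ denotes any function $\Phi(t)\ge1$ with $\int_0^T\Phi^2\le\Lambda^N$. It may change from line to line, and it absorbs powers of $L$ and $\Lambda$. For example, \eqref{boot} gives $\nu\|a\|_2\le\Phi$.

\begin{lemma}\label{Lpoint}
At every time,
\begin{gather}
\|u\|_{13/6}\ls\nu^{-3/2},\qquad \|A\|_{L^\infty}\ls L,\qquad \|a\|+\|\nabla p\|\ls1,\label{p1}\\
\|a\|_1\ls1+\sqrt Q,\qquad \sqrt\nu\|u\|_2\ls1+\sqrt P,\qquad |y|_1\ls\sqrt E+L,\label{p2}\\
|\dot\om|_0\ls\sqrt E+\sqrt Q+\Lambda,\qquad |\dot e|_{-1/2}\ls\sqrt Q+L^2,\qquad |\dot e|_{1/2}\ls\|a\|_2+L\|u\|_2 .\label{p3}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{vort}, $\|\om\|_{7/6}\ls\nu^{-1}\sqrt Q+|g-2m|_{2/3}$. So \eqref{dc} bounds $\|u\|_{13/6}$. Since $H^{7/6}\subset C^{1/6}$, \eqref{log} bounds $A$.

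Split $a$ into a gradient and $\nabla^\perp\Delta_D^{-1}(\nu\Delta\om)$. The second part has norm at most $\nu\|\nabla\om\|\le1$. The first is bounded by $\|\tr A^2\|+|y|_0\ls1$. This bounds $a$, and hence $\nabla p=\nu\nabla^\perp\om-a$.

The first two bounds in \eqref{p2} follow from \eqref{dc} and \eqref{divs}, and the third from the definition of $Y$. Finally, \eqref{p3} follows from \eqref{dots} and $\dot\om|_\Gamma=g_t+Vg_\al-2\dot m$.
\end{proof}

\begin{lemma}\label{Lpress}
We have
\begin{equation}\label{pr}
\|\nabla\dot p+b\|\le\Phi,\qquad |\dot p|_0\ls\sqrt E+L,\qquad |X|_{1/2}\ls\sqrt E+\Phi,\qquad |X|_0\le\Phi\,\N^{1/5}.
\end{equation}
\end{lemma}

\begin{proof}
Applying $D_t$ to \eqref{ns} gives
\[
\nabla\dot p+b=\nu\nabla^\perp\dot\om+F,\qquad F=A^T\nabla p-\nu(A^T\nabla\om)^\perp,\qquad \|F\|\ls L .
\]
Since $\nu\|\nabla\dot\om\|\ls\nu\|a\|_2$, the first bound follows.

Let $f\in L^2(\Gamma)$ have mean zero, and let $G$ be harmonic with $\p_nG=f$. Then
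\[
\int_\Gamma\dot pf=\int_\Omega(F-b)\cdot\nabla G+\nu\int_\Gamma\dot\om\,G_s\ls\big(\sqrt E+L+\nu|\dot\om|_0\big)|f|_0 .
\]
Also $\int_\Gamma\dot p=-\int_\Gamma(e\ka+2\nu\dot e)=O(L)$. With \eqref{p3} this proves the second bound.

The third bound follows from $X=\dot p+2\nu\dot e$, the first two bounds and \eqref{p3}. By \eqref{X}, $|X|_{-1/3}\ls L$. The last bound follows from $|X|_0\le|X|_{-1/3}^{3/5}|X|_{1/2}^{2/5}$.
\end{proof}

\section{Vorticity estimates}

\begin{lemma}\label{Lvort}
For $t\le T$,
\begin{gather}
\|\om(t)\|^2+2\int_0^tP=\|\om(0)\|^2+O(\nu^{1/5}),\label{ens}\\
\sup_{[0,T]}P+\int_0^T\big(Q+\nu^2\|\om\|_2^2+\|a\|_1^2+\|\nabla p\|_1^2\big)\ls P(0)+L .\label{hoff}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{X} and \eqref{pr}, $|m|_{3/2}\ls\sqrt E+\Phi+\|u\|_2$. So $\nu|m|_{3/2}$ has norm at most one in $L^2(0,T)$. By \eqref{vort},
\begin{equation}\label{om2}
\nu\|\om\|_2\ls\sqrt Q+\nu|m|_{3/2}+1 .
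\end{equation}
The trace inequality and \eqref{boot} now give
\[
\int_0^T|\nu\p_n\om|_0^2\ls\int_0^T\sqrt{\nu P}\;\nu\|\om\|_2\ls\nu^{49/100}.
\]
Multiply the vorticity equation by $\om$, and by $\dot\om$:
\[
\frac12\frac d{dt}\|\om\|^2+P=\nu\int_\Gamma\om\,\p_n\om,\qquad
\frac12\frac{dP}{dt}+Q=\nu\int_\Gamma\dot\om\,\p_n\om-\nu\int_\Omega\nabla\om\cdot A\nabla\om .
\]
By \eqref{p3} and \eqref{boot}, the time integrals of both boundary terms are $O(\nu^{1/5})$. The first identity gives \eqref{ens}, and so $\int_0^TP\ls1$. The last term of the second identity is $O(LP)$. Hence $\sup P+\int Q\ls P(0)+L$. The rest of \eqref{hoff} follows from \eqref{om2}, \eqref{p2} and \eqref{ns}.
\end{proof}

From now on we may use $P\le\Lambda^N$ and $\sqrt Q\le\Phi$.

\begin{lemma}\label{Llow}
We have
\begin{gather}
\|a\|_{1+\theta}+\|a\|_{L^\infty}+|\ka|_{3/2}+\|\dot v\|_1+\|\dot S\|\le\Phi,\qquad |\pi|_{1/2}\le\Phi^2,\label{low1}\\
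|U|_{5/2}+|e^\circ|_1\ls\sqrt E+\Phi,\label{low2}\\
|\mathcal R(w)|\le\Phi^2\|w\|+\Phi\sqrt\nu\|w\|_1 .\label{low3}
\end{gather}
\end{lemma}

\begin{proof}
Interpolation gives $\|a\|_{1+\theta}\ls\Lambda(\|a\|_1+\nu\|a\|_2)\le\Phi$, and $H^{1+\theta}\subset L^\infty$. Apply \eqref{dc2} to $\D u$, for which $2n\cdot\D u\,\tau=g$. With \eqref{hoff} this gives $\nu|e|_{3/2}\le\Phi$. Hence $|\ka|_{3/2}=|p+2\nu e|_{3/2}\le\Phi$. The bound on $\pi$ follows, since $a_\tau\in H^{1/2+\theta}(\Gamma)$ is a multiplier on $H^{1/2}$.

Next, $\dot v=a-\nabla\phi_t-Su$, and differentiating $v\cdot n=0$ gives $\dot v\cdot n=mv_\tau$. So the harmonic function $\phi_t$ satisfies
\[
\p_n\phi_t=y-n\cdot Su-mv_\tau ,
\]
which is bounded in $H^{1/2}$. Therefore $\|\nabla\phi_t\|_1\ls1$. This gives the bounds on $\dot v$ and on $\dot S=\nabla^2\phi_t+u\cdot\nabla S$.

The bound on $U$ follows from \eqref{X} and \eqref{pr}. Apply \eqref{dc2} to $S$, for which $n\cdot S\tau=U_s-\ka\phi_s$. This gives $\|S\|_2\ls\sqrt E+\Phi$ and proves \eqref{low2}.

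For \eqref{low3}, insert \eqref{p1} and \eqref{pr} into \eqref{R}. The product $|\nabla p||\nabla a|$ is bounded in $L^2$ by $C_\theta\|\nabla p\|_1\|a\|_{1+\theta}\le\Phi^2$. On $\Gamma$ we use
\[
\sqrt\nu\,|\nabla a|_0\ls\|a\|_1+\nu\|a\|_2,\qquad |\dot g|_0\ls\Lambda,\qquad |\ddot g|_0\ls\nu^{-1/4}(1+\|a\|_1).\qedhere
\]
\end{proof}

\section{Energy estimates}\label{Senergy}

\subsection{Half a derivative on the surface}

\begin{lemma}\label{Lvir}
We have $\sqrt\nu\,|y|_{3/2}\le\Phi$ and $\sqrt\nu\|a\|_2\ls\sqrt\nu\|\nabla\dot\om\|+\Phi$.
\end{lemma}

\begin{proof}
Let $G$ be the harmonic extension of $y$, and put $z=\p_nG$ and $w=\nabla G$. Then $\|w\|\ls1$ and $|z|_0\ls\sqrt E+L$. On $\Gamma$ we have $n\cdot\nabla^2G\,\tau=z_s-\ka y_s$ and $n\cdot\nabla^2G\,n=-y_{ss}-\ka z$. Hence
\[
\|\nabla^2G\|^2=\int_\Gamma\nabla G\cdot\p_n\nabla G=2\int_\Gamma y_sz_s-\int_\Gamma\ka(y_s^2+z^2).
\]
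By \eqref{Xdot},
\[
\int_\Gamma y_sz_s=\int_\Gamma\dot Xz+2\int_\Gamma em\,z_s+\int_\Gamma(2eX-\pi)z .
\]
The second term on the right is $O(\|u\|_2\|G\|_2)$, and the third is at most $\Phi^2\N$.

For the first term we use \eqref{W}. We have $\Delta\dot G=\dv(2\D u\nabla G)$ and $\dot G|_\Gamma=\dot y$. So $\|\dot w\|\ls\|b\|_1+\Phi$. Altogether,
\[
\|\nabla^2G\|^2+2\frac d{dt}\int_\Omega b\cdot w\ls\|b\|\,\|b\|_1+\Phi^2\N+\big(\nu\|b\|_1+\|u\|_2+\Phi\big)\|G\|_2 .
\]
Multiply by $\nu$, use Young's inequality and integrate in time. We have $\nu\|b\|\|b\|_1\le\sqrt{\nu ED}$ and $\nu\|u\|_2^2\le\Lambda^N$. With \eqref{boot} we get $\nu\int_0^T\|G\|_2^2\le\Lambda^N$, which is the first claim. The second follows from \eqref{dc} and \eqref{divs}, since $\sqrt\nu\|\tr A^2\|_1\ls L\sqrt\nu\|u\|_2$.
\end{proof}

\subsection{Material derivative of the vorticity}

\begin{lemma}\label{LQ}
For every $\epsilon\in(0,1)$,
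\[
\frac{dQ}{dt}+\nu\|\nabla\dot\om\|^2\le\epsilon D+\frac C\epsilon\,(E+\Phi^2).
\]
\end{lemma}

\begin{proof}
Differentiating the vorticity equation gives $\ddot\om=\nu\dv(\nabla\dot\om-2\D u\nabla\om)$. Let $f=\dot\om|_\Gamma=\dot g-2\dot m$. By \eqref{p3}, \eqref{dots} and Lemma \ref{Lvir},
\[
|f|_0\ls\sqrt E+\Phi,\qquad \sqrt\nu\,|f|_{1/2}\le\Phi .
\]
Let $\tilde f$ be the harmonic extension of $f$, multiplied by a cutoff to a layer of width $\nu$. Then
\[
\|\tilde f\|\ls\sqrt\nu\,|f|_0,\qquad \sqrt\nu\|\nabla\tilde f\|\ls|f|_0+\sqrt\nu\,|f|_{1/2}.
\]
Testing with $\dot\om-\tilde f\in H^1_0$ gives
\[
\frac12\frac{dQ}{dt}+\nu\|\nabla\dot\om\|^2=\int_\Omega\ddot\om\tilde f+\nu\int_\Omega\nabla\dot\om\cdot\nabla\tilde f+2\nu\int_\Omega\D u\nabla\om\cdot\nabla(\dot\om-\tilde f).
\]
By \eqref{divs}, the first term on the right is $O((\sqrt D+\Phi)(\sqrt E+\Phi))$. The other two are
\[
O\big((\sqrt E+\Phi)\sqrt\nu\|\nabla\dot\om\|+E+\Phi^2\big).
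\]
Young's inequality completes the proof.
\end{proof}

\subsection{The multiplier}
Define
\begin{equation}\label{mult}
\begin{split}
w&=b-3Aa-5\big(v\cdot\nabla a-(\nabla v)a-v\dv a\big)=b+w',\\
w'&=(2A-5S)a-5v\cdot\nabla a+5v\dv a .
\end{split}
\end{equation}
The bracket in the first line is divergence free because $\dv v=0$. So $\dv w=0$, by \eqref{divs}. Put
\[
f=2ey+10\,v_\tau em,\qquad \mathcal F=\frac E2+\int_\Omega b\cdot w'-\int_\Gamma Xf .
\]

\begin{lemma}\label{Lmult}
We have $|\mathcal F-E/2|\le E/4+C(Q+L^4)$ and
\[
\frac{d\mathcal F}{dt}+\frac DC\le C\big(E+\nu\|a\|_2^2\big)+\Phi^2\N^{3/4}.
\]
\end{lemma}

The point is that the constant in front of $E$ does not contain $L$.

\begin{proof}
By \eqref{p1} and \eqref{p2}, $\|w'\|\ls L+\sqrt Q$. Also $|f|_0\ls L$ and $|f|_{1/2}\ls\|u\|_2$. Writing $X=\dot p+2\nu\dot e$, we get from \eqref{pr} and \eqref{p3}
\[
\Big|\int_\Gamma Xf\Big|\ls L(\sqrt E+L)+\nu(\sqrt Q+L^2)\|u\|_2\ls L(\sqrt E+L).
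\]
This proves the first claim.

For the second we insert \eqref{mult} into \eqref{W}. We call a term \emph{admissible} if it is bounded by $CE+\Phi^2\N^{3/4}$, and we write $\equiv$ for equality up to admissible terms.

\emph{Step 1: the interior terms.} We have $\dot A=\nabla a-A^2$ and
\[
D_t(v\cdot\nabla a)=v\cdot\nabla b+(\dot v-Av)\cdot\nabla a,\qquad D_t\dv a=2\tr(A\nabla a).
\]
Hence, by \eqref{low1},
\[
\dot w'=(2A-5S)b-5v\cdot\nabla b+O_{L^2}(\Phi^2).
\]
Moreover $\int_\Omega b\cdot(v\cdot\nabla b)=0$, since $v$ is divergence free and tangent to $\Gamma$. Therefore
\begin{align*}
\int_\Omega(\dot b+2A^Tb)\cdot w&=\frac d{dt}\Big(\frac12\|b\|^2+\int_\Omega b\cdot w'\Big)-\int_\Omega b\cdot\dot w'+2\int_\Omega b\cdot Ab+2\int_\Omega b\cdot Aw'\\
&\equiv\frac d{dt}\Big(\frac12\|b\|^2+\int_\Omega b\cdot w'\Big)+5\int_\Omega b\cdot Sb .
\end{align*}
The terms $\int b\cdot Ab$ have cancelled. The last integral is admissible because $S$ is bounded.

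\emph{Step 2: the viscous terms.} From \eqref{mult}, \eqref{p2} and \eqref{low1},
\[
\sqrt\nu\|w'\|_1\ls\sqrt\nu\|a\|_2+\Phi .
\]
Also $\|w\|\ls\sqrt{\N}+L$. Korn's inequality and \eqref{low3} give
\[
2\nu\int_\Omega\D b:\nabla w-\mathcal R(w)\ge\frac DC-C\big(E+\nu\|a\|_2^2\big)-\Phi^2\N^{3/4}.
\]

\emph{Step 3: the boundary term.} On $\Gamma$ we have
\[
n\cdot Aa=ma_\tau-ey,\qquad n\cdot\big(v\cdot\nabla a-(\nabla v)a\big)=\p_s(v_\tau y).
\]
With \eqref{dots} this gives
\[
w_n=\dot y-2ma_\tau+3ey-5\p_s(v_\tau y),\qquad |w_n-\dot y|_0\ls\sqrt E+\Phi .
\]
By \eqref{low1}, $|\int\pi w_n|\ls\Phi^2\|w\|$. By \eqref{pr}, $|\int eX(w_n-\dot y)|\le\Phi^2\N^{7/10}$. So \eqref{Xdot} gives
\begin{equation}\label{b1}
\int_\Gamma\dot Xw_n\equiv\int_\Gamma Y\p_sw_n-2\int_\Gamma eX\dot y .
\end{equation}

We now compute $\p_sw_n$. Use $\p_s\dot y=D_ty_s+ey_s$ and $y_s=Y+2em$, and then \eqref{X} and \eqref{dots}. The two terms containing $\p_sa_\tau$ cancel, and we get
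\[
\p_s(\dot y-2ma_\tau)=\dot Y+3eY+2Xa_\tau+2m(\ka y+m^2).
\]
Since $\p_sv_\tau=e-e^\circ$, we also have
\[
3\p_s(ey)-5\p_s^2(v_\tau y)=-5\p_s(v_\tau Y)+5\p_s(e^\circ y)-\p_sf .
\]
The terms which are quadratic in $Y$ give
\begin{align*}
\int_\Gamma Y\big(\dot Y+3eY-5\p_s(v_\tau Y)\big)&=\frac12\frac d{dt}|Y|_0^2+\int_\Gamma\Big(-\frac12e+3e-\frac52(e-e^\circ)\Big)Y^2\\
&=\frac12\frac d{dt}|Y|_0^2+\frac52\int_\Gamma e^\circ Y^2 .
\end{align*}
So $e$ cancels here too, and $e^\circ$ is bounded. By \eqref{low2},
\[
|e^\circ y|_1\ls|y|_1+|e^\circ|_1\ls\sqrt E+\Phi .
\]
By \eqref{pr} and \eqref{low1}, $|Xa_\tau|_0\le\Phi^2\N^{1/5}$. Hence
\begin{equation}\label{b2}
\int_\Gamma Y\p_sw_n\equiv\frac12\frac d{dt}|Y|_0^2+\int_\Gamma Y_sf .
\end{equation}

In the last integral we use \eqref{Xdot} again and integrate by parts in time:
\[
\int_\Gamma Y_sf=-\frac d{dt}\int_\Gamma Xf+\int_\Gamma X(\dot f-ef)+\int_\Gamma\pi f .
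\]
Here
\[
\dot f=2e\dot y+\dot e\,(2y+10v_\tau m)+10e\,(m\,\dot v\cdot\tau+v_\tau\dot m).
\]
The first term of $\dot f$ cancels the last term of \eqref{b1}. The function $2y+10v_\tau m$ is a multiplier on $H^{1/2}$, so the second term contributes
\[
O\big(|X|_{1/2}|\dot e|_{-1/2}\big)=O\big((\sqrt E+\Phi)\Phi\big).
\]
The third term and $ef$ contribute $O(L|X|_0(\sqrt E+\Phi))$. Finally $|\int\pi f|\le\Phi^2$. All of these are admissible. With \eqref{b1} and \eqref{b2} we obtain
\[
\int_\Gamma\dot Xw_n\equiv\frac d{dt}\Big(\frac12|Y|_0^2-\int_\Gamma Xf\Big).
\]
Adding the three steps proves the lemma.
\end{proof}

\subsection{The a priori estimate}
Let
\[
\|h\|_*=\sup_{[0,T]}\big(|h|_3+|h_t|_{7/4}+|h_{tt}|_{3/4}\big)+\|h_{tt}\|_{C^{1/3}([0,T];L^2)} .
\]

\begin{proposition}\label{Papriori}
There are absolute constants $N$ and $\theta_0$ with the following property. Let $\theta\le\theta_0$, and let $\nu$ be small depending on $M$, $\theta$ and the collar. If \eqref{A} holds and $I(0)\le\Lambda$, then
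\[
\N(T)+\sup_{[0,T]}I+\|h\|_{L^2(0,T;H^{7/2})}+\|h\|_*\le\Lambda^N .
\]
Moreover \eqref{p1}, \eqref{ens} and \eqref{hoff} hold. In particular, the solution can be continued as long as \eqref{A} holds and it lies in the collar.
\end{proposition}

\begin{proof}
The proof of \eqref{p1} applies at $t=0$ and gives $\N(0)\ls\Lambda^2$. So \eqref{boot} holds for a short time. As long as it holds, Lemmas \ref{Lmult} and \ref{Lvir} give
\[
E(t)+\int_0^tD\le C\Big(Q(t)+\int_0^t\big(E+\nu\|\nabla\dot\om\|^2\big)\Big)+\Lambda^N\N(t)^{3/4}.
\]
Insert Lemma \ref{LQ} with $\epsilon$ small, and use \eqref{hoff} and Lemma \ref{Lvir} for the other parts of $\N$. We get
\[
\N(t)\le C\int_0^t\N+\Lambda^N\N(t)^{3/4}.
\]
By the inequalities of Young and Gronwall, $\N(t)\le\Lambda^N$. This improves \eqref{boot}, which therefore holds on $[0,T]$.

By \eqref{low1} and \eqref{low2}, $|h|_{7/2}+|h_t|_{5/2}\le\Phi$. Since $|V|_1\ls L$, \eqref{htt} gives $|h_{tt}|_1\le\Phi$. The inequalities
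\[
\frac d{dt}|h|_3^2\le2|h|_{7/2}|h_t|_{5/2},\qquad \frac d{dt}|h_t|_{7/4}^2\le2|h_t|_{5/2}|h_{tt}|_1
\]
bound $|h|_3$ and $|h_t|_{7/4}$ at all times. Then \eqref{htt} bounds $|h_{tt}|_{3/4}$, and the bound on $I$ follows.

It remains to treat the time regularity of $h_{tt}$. The functions $V$, $h_{t\al}$ and $h_{\al\al}$ are bounded, and their time derivatives have $L^2(\mathbb T)$ norm at most $\Phi$. By \eqref{dots} and \eqref{divs}, $y_t=\dot y-Vy_\al$ satisfies $|y_t|_{-1/2}\le\Phi$. Since also $|y|_1\le\Lambda^N$, the function $y$ is bounded by $\Lambda^N$ in $C^{1/3}_tL^2$. The same bound for $h_{tt}$ follows from \eqref{htt}. The last assertion follows from Proposition \ref{local}.
\end{proof}

\section{Stability estimate}\label{Sstab}

Let $\beta\in(0,1/4)$ be the absolute constant of Lemma \ref{Ldata} below.

\begin{proposition}\label{Pstab}
There is $T_1>0$, depending only on $M$ and the collar, such that the following holds for $T\le T_1$ and small $\nu$.

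Let $(h,u)$ be as in Proposition \ref{Papriori}, with $P(0)\le1$. Let $(\tilde h,\tilde u)$ lie in the same collar. Assume that it is either a Yudovich solution, or a smooth solution with viscosity $\tilde\nu\le\nu$ and $|\tilde g|\le M$. Assume also that
\[
|\tilde h|_{8/3}+\|\tilde u\|_{W^{1,4}}\le M,\qquad \|J\|_{L^2(0,T)}\le\nu^{-\beta/10},\quad\text{where }J=1+|h|_{7/2}+|\tilde h|_{7/2}.
\]
If $d(0)\le M\nu^{2\beta}$, then $d(t)\le\nu^{\beta/3}$ on $[0,T]$.
\end{proposition}

\begin{proof}
Put $\Xi=L+\|a\|_1+\|\nabla p\|_1$. By \eqref{hoff},
\[
P\ls L,\qquad \int_0^t\Xi\ls L\sqrt t .
\]

\emph{Step 1: extension of the first solution.} Let $\zeta=r-h(t,\al)$ and
\[
\Psi^\flat(\al,\zeta)=\Psi(\al,h+\zeta)-\Psi(\al,h).
\]
Particles move by $\dot\al=\Psi^\flat_\zeta$ and $\dot\zeta=-\Psi^\flat_\al$. Extend $\Psi^\flat$ to $0<\zeta\le r_0/4$ as an odd function of $\zeta$. This defines a divergence-free extension $\bar u$ of $u$, which is bounded and has $|\nabla\bar u|\ls L$. From now on $D_t=\p_t+\bar u\cdot\nabla$.

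The outer trajectories are the images of the inner ones under $(\al,r)\mapsto(\al,r')$, where $r'=2h-r$. Thus
\[
\ddot r'=2\big(h_{tt}+2\dot\al h_{t\al}+\dot\al^2h_{\al\al}+\ddot\al h_\al\big)-\ddot r .
\]
The derivatives of $h$ in this formula are bounded and do not depend on $\zeta$. Hence $D_t\bar u$ is continuous across $\Gamma$, and $\p_\zeta D_t\bar u$ has $L^2$ norm $O(\Xi)$.

Let $\bar p$ be an extension of $p$ with $\|\nabla\bar p\|_{H^1}\ls\Xi$. Define
\[
\rho=\tilde h-h,\qquad w=\tilde u-\bar u\ \text{ in }\tilde\Omega,\qquad \eta^2=\|w\|^2_{L^2(\tilde\Omega)}+|\rho|_1^2,\qquad \eta_0=\nu^\beta .
\]
Then $\eta\ls d^{1/2}$ and $d\ls\eta^{1/2}$. We work on a time interval where $\eta\le\eta_0^{4/5}$.

The residual $R=D_t\bar u+\nabla\bar p$ equals $\nu\nabla^\perp\om$ in $\Omega$. So $|R|_0^2\ls\sqrt{\nu P}\,\Xi$ on $\Gamma$. Integrating $\p_\zeta R$ across the strip $\tilde\Omega\setminus\Omega$, whose width is $O(\eta)$, gives
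\[
\|R\|_{L^2(\tilde\Omega)}\ls\sqrt{\nu P}+\eta^{1/2}|R|_0+\Xi\eta\ls\eta_0+\Xi\eta .
\]

Let $\tilde D_t=\p_t+\tilde u\cdot\nabla$ and $q=\tilde\ka-\bar p|_{\tilde\Gamma}$. Subtracting the equations, we get for every divergence-free $W$
\begin{equation}\label{diff}
\int_{\tilde\Omega}\tilde D_tw\cdot W=-\int_{\tilde\Omega}(w\cdot\nabla\bar u+R)\cdot W-\int_{\tilde\Gamma}q\,W\cdot\tilde n+O\big(\nu\|W\|_{H^1}\big).
\end{equation}

\emph{Step 2: the surface.} Define $z$ by $z\,d\al=w\cdot\tilde n\,d\tilde s$, so that $|z|_{-1/2}\ls\eta$. By \eqref{htt},
\begin{equation}\label{rho}
\rho_t=z-\p_\al[\Psi^\flat(\al,\rho)].
\end{equation}
Here $\Psi^\flat(\al,\rho)=V\rho+O(L\rho^2)$, and $|\p_\al[\Psi^\flat(\al,\rho)]|_0\ls L\eta$.

The curvature is the variational derivative of $\int|\gamma_\al|\,d\al$ with respect to $h$. Its linearization is therefore $-\mathcal A\rho+b_0\rho$, where
\[
\mathcal A\rho=\p_\al(B\rho_\al),\qquad B=|\gamma_\al|^{-3},\qquad |b_0|_{2/3}\ls1 .
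\]
The functions $B_t$ and $B_\al$ are bounded. The quadratic remainder in $\tilde\ka-\ka$ has $H^{1/2}$ norm $O(|\rho|_{8/5}|\rho|_{5/2})$. By interpolation between $H^1$ and $H^{7/2}$, this is $O(\eta^{29/25}J)$.

Next, $\nu|e|_{1/2}\ls\eta_0$. The difference $\bar p(\al,\tilde h)-p(\al,h)$ is $\rho$ times an average of traces of $\bar p_r$ on Lipschitz graphs. So its $H^{1/2}$ norm is $O(\Xi\eta)$. Put $\Xi'=\Xi+L\eta_0^{1/10}J$. We have shown that
\begin{gather*}
q=-\mathcal A\rho+q_1,\qquad |q_1|_{1/2}\ls\Xi'\eta+\eta_0,\\
|\mathcal A\rho|_{-1}\ls\eta,\qquad |\mathcal A\rho|_{3/2}\ls J,\qquad |\mathcal A\rho|_1\ls\eta^{1/5}J .
\end{gather*}

In this proof, $\equiv$ means equality up to $O(\Xi'(\eta^2+\eta_0^2))$. Let
\[
\mathcal E=\frac12\int_{\tilde\Omega}|w|^2+\frac12\int_{\mathbb T}(B\rho_\al^2+\rho^2),
\]
which is comparable to $\eta^2$. Use \eqref{diff} with $W=w$, and \eqref{rho}. The two terms $\int\mathcal A\rho\,z$ cancel, and
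\begin{equation}\label{bad}
\frac{d\mathcal E}{dt}\equiv\int_{\mathbb T}\mathcal A\rho\;\p_\al[\Psi^\flat(\al,\rho)]\equiv\int_{\mathbb T}\mathcal A\rho\;\p_\al(V\rho)\equiv\int_{\mathbb T}\mathcal A\rho\;\rho V_\al .
\end{equation}
In the second step we bounded the error by $|\mathcal A\rho|_1L\eta^2$. In the third we used
\[
\int\mathcal A\rho\,V\rho_\al=-\frac12\int(V/B)_\al B^2\rho_\al^2 .
\]

\emph{Step 3: the correction.} Subscripts $\la$ and $\le\la$ denote Littlewood--Paley projections on $\mathbb T$, with $\la$ dyadic. We have
\[
\|V_\la\|_{L^\infty}+\|V-V_{\le\la}\|_{L^\infty}\ls\min(L\la^{-1},\la^{-3/4}).
\]
Let $\la_0$ be a large constant, and let $\bar\la$ be dyadic and comparable to $\eta_0^{-3/4}$. Let $\chi$ be a cutoff which equals one on $[-1,1]$ and is supported in $[-2,2]$. With all sums over $\la_0\le\la\le\bar\la$, define
\[
F_\la=\rho_{\le\la/8}V_\la,\qquad F=\sum F_\la,\qquad \varphi_\la=\chi(\la\zeta)F_\la,\qquad W=\nabla^\perp\sum\varphi_\la .
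\]
Since $\bar\la|\rho|\le1$, we have $W\cdot\tilde n\,d\tilde s=-F_\al\,d\al$ on $\tilde\Gamma$.

For functions $G_\la(\al)$ with frequencies $O(\la)$, Schur's test applied to the supports in $\zeta$ gives
\begin{equation}\label{schur}
\Big\|\nabla\sum\chi(\la\zeta)G_\la\Big\|_{L^2}^2\ls\sum\la|G_\la|_0^2 .
\end{equation}
Consequently
\[
\|W\|_{L^2}\ls\la_0^{-1/4}\eta,\qquad |F|_{1/2}\ls\eta,\qquad \|\nabla W\|_{L^\infty}\ls L\eta\bar\la\ls L .
\]

We claim that $\|D_tW\|_{L^2}\ls\Xi\eta$. The coefficients which convert derivatives $\p=\p_\al,\p_\zeta$ into Cartesian derivatives are bounded, and so are their material derivatives. Let $D_\la=\p_t+V_{\le\la}\p_\al$. On the support of $\varphi_\la$ we have $D_t=D_\la+O(L/\la)\p$. So
\[
D_t\p\varphi_\la=\p\big(\chi(\la\zeta)D_\la F_\la\big)+O(L)\big(|\p\varphi_\la|+\la^{-1}|\p^2\varphi_\la|\big).
\]
The last terms sum to $O(L\eta)$ in $L^2$. By \eqref{rho},
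\[
|D_\la\rho_{\le\la/8}|_0\ls|z_{\le\la/8}|_0+L\eta .
\]
By the usual commutator estimate, $D_\la V_\la=(\dot V)_\la+O_{L^\infty}(L\la^{-3/4})$. Moreover $|\dot V|_{1/2}\ls1+\|a\|_1$. Hence
\[
\sum\la|D_\la F_\la|_0^2\ls L^2\sum\la^{-1}|z_{\le\la/8}|_0^2+L^2\eta^2+|\dot V|_{1/2}^2\eta^2\ls\Xi^2\eta^2 ,
\]
and the claim follows from \eqref{schur}.

Since $\tilde D_tW=D_tW+w\cdot\nabla W$, equation \eqref{diff} now gives
\begin{equation}\label{corr}
\frac d{dt}\int_{\tilde\Omega}w\cdot W\equiv\int_{\mathbb T}qF_\al\equiv-\int_{\mathbb T}\mathcal A\rho\,F_\al .
\end{equation}

\emph{Step 4: conclusion.} With sums over all dyadic frequencies,
\[
\rho V_\al-F_\al=\sum_\mu\rho_\mu\,\p_\al V_{<8\mu}-\sum_\la\p_\al\rho_{\le\la/8}\,V_\la+\sum_{\la<\la_0}\p_\al F_\la+\sum_{\la>\bar\la}\p_\al F_\la .
\]
The first three sums have $H^1$ norm $O(L\eta)$. For the second sum this is the paraproduct bound of Coifman and Meyer \cite{CM}, with $\rho_\al\in L^2$ and $V_\al\in L^\infty$. The last sum has $H^{-3/2}$ norm $O(L\eta\bar\la^{-3/2})=O(L\eta\,\eta_0^{9/8})$. Hence
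\[
\int\mathcal A\rho\,(\rho V_\al-F_\al)\equiv0 .
\]
Adding \eqref{bad} and \eqref{corr}, we obtain
\[
\frac d{dt}\Big(\mathcal E+\int_{\tilde\Omega}w\cdot W\Big)\ls\Xi'(\eta^2+\eta_0^2).
\]
For $\la_0$ large, the quantity in brackets is comparable to $\eta^2$. Since $\int_0^t\Xi'\ls L\sqrt t$, we get
\[
\eta(t)\le C\eta_0e^{CL\sqrt t}=C\nu^{\beta-C\sqrt t}.
\]
Choose $T_1$ with $C\sqrt{T_1}\le\beta/6$. Then $\eta\le C\eta_0^{5/6}$, which improves the assumed bound. Finally $d\ls\eta^{1/2}\le\nu^{2\beta/5}$.
\end{proof}

\section{Uniform regularity and local existence}

\subsection{Interpolation}

\begin{lemma}\label{Lint}
There is an absolute constant $c_1>0$ such that every function $h$ on $[0,T]\times\mathbb T$ satisfies
\[
\K[h](t)\le\K[h](0)+C\|h\|_*t^{c_1}.
\]
If moreover $\sup|h|_0\le\delta\le1$ and $T\ge4\delta^{1/4}$, then $\sup\K[h]\le C(1+\|h\|_*)\delta^{c_1}$.
\end{lemma}

\begin{proof}
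The functions $h,h_t,h_{tt}$ are H\"older continuous in time with values in $L^2$. They are bounded in spaces strictly stronger than those in $\K$. So the first claim follows by interpolation. For the second, finite differences with step $\delta^{1/4}$ give
\[
|h_t|_0+|h_{tt}|_0\le C\delta^{1/2}+C\|h\|_*\delta^{1/12},
\]
and we interpolate again.
\end{proof}

\subsection{Construction of the data}
Let $h_0$ be the height function of a state, and let $h_1=|\gamma_\al|U$. For $5/3\le\sigma<2$ put
\[
Z_\sigma=|h_0|_{\sigma+2}+|h_1|_{\sigma+1/2}+\|\om_0\|_{L^\infty}.
\]

\begin{lemma}\label{Ldata}
There is an absolute constant $\beta\in(0,1/4)$ with the following property. Let $Z_\sigma<\infty$, $|h_0|\le r_0/16$ and $t_1\in(0,\infty]$. For small $\nu$ there are smooth data and a compatible stress $g$, vanishing for $t\ge t_1$, such that
\begin{gather*}
\K[h](0)+\|\om(0)\|_{L^\infty}+\|g\|_{L^\infty}\le M_0,\qquad P(0)\le1,\qquad \|g\|_{C^2}\le\nu^{-1/4},\\
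I(0)+\sup_t\big(|g_t|_0+|g_\al|_0\big)\le C(Z_\sigma,t_1)\,\nu^{-4\beta(2-\sigma)}L^3 .
\end{gather*}
Their distance to the given state is at most $M_0\nu^{2\beta}$, and their vorticities converge to $\om_0$ in $L^2$. The constant $M_0$ depends only on $Z_{5/3}$ and the collar.
\end{lemma}

\begin{proof}
Let $\delta=\nu^{4\beta}$. Mollify $h_0$ and $h_1$ at scale $\delta$. Set $\om_0$ equal to zero in a layer of width $C\delta$ along the boundary, and mollify the result at scale $\delta$. These three functions determine a smooth state.

On the intersection of the two domains, the difference of the stream functions has Laplacian $O(\delta^{1/2})$ in $H^{-1}$. With a suitable normalization, its boundary values are Lipschitz and of size $O(\delta)$. So the distance between the two states is $O(\delta^{1/2})$.

Consider the time derivatives of the formal solution at $t=0$, up to order four. By elliptic regularity their $C^4$ norms are at most $\delta^{-N}$, with $N$ absolute. We take $\beta$ so small that $\delta^{-N}\le\nu^{-1/100}$. Then all terms carrying a factor $\sqrt\nu$ or $\nu$ are $O(1)$. So it is enough to estimate $y$ and $b$ at $t=0$ for $\nu=0$. By \eqref{log}, $\|A\|_{L^\infty}\ls L$.

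Write $p=p_0+p_1$, where $p_0=-\Delta_D^{-1}\tr A^2$, and $p_1$ is the harmonic extension of $\ka$. Then $\|\nabla^2p_0\|_{L^q}\ls q^3$, and \eqref{log} gives $\|\nabla^2p_0\|_{L^\infty}\ls L^3$. Since $y=-\p_np$,
\[
|y|_{2/3}\ls1+|\ka|_{5/3},\qquad |y|_1\ls L^3+|\ka|_2\ls L^3+\delta^{\sigma-2}.
\]
Next, $b=-\nabla\dot p-A^Ta$. By \eqref{divs}, $\Delta\dot p=-\dv(3Aa+A^Ta)$, and $\dot p|_\Gamma=X$. So \eqref{X} gives
\[
\|b\|\ls L+|X|_{1/2}\ls L+\delta^{\sigma-2}.
\]
With \eqref{htt}, this proves the bounds on $\K[h](0)$ and $I(0)$.

Let $g_j(\al)$ be the $j$-th time derivative of $\om+2m$ at $t=0$, taken at fixed $\al$. It does not depend on $g$. Since $\om$ vanishes near $\Gamma$, we have $g_0=2m$ and $g_1=2(\dot m-Vm_\al)$. Hence
\[
\|g_0\|_{L^\infty}\ls1,\qquad |g_0|_1+|g_1|_0\ls L^3+\delta^{\sigma-2}.
\]
With $\chi$ as in Section \ref{Sstab}, put
\[
g=\chi(2t/t_1)\,g_0+\sum_{j\ge1}\chi(t/\tau_j)\,g_j\frac{t^j}{j!}.
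\]
Take $\tau_1=\tau_2=\delta^{N}$. For $j\ge3$, take $\tau_j\le\delta^N$ so small that the series converges in $C^\infty$ and its tail has $C^2$ norm at most one. This is Borel's construction. Then $g$ is compatible with the data and satisfies the stated bounds.
\end{proof}

\subsection{A dyadic family of solutions}
Fix $\theta_*\le\theta_0$ with $N\theta_*\le\beta c_1/100$, where $N$ is the constant of Proposition \ref{Papriori} and $c_1\le1$. Fix $\sigma_*\in(5/3,2)$ with $4\beta(2-\sigma_*)<\theta_*$. Let $\nu_j=2^{-j}$. Let $(h^j,u^j)$ be the solution with viscosity $\nu_j$ and the data of Lemma \ref{Ldata}, with $t_1=\infty$.

\begin{proposition}\label{Pchain}
Consider a Yudovich state with $|h_0|\le r_0/16$. There are $T_0>0$ and $j_0$, depending only on $Z_{\sigma_*}$ and the collar, such that for $j\ge j_0$ the solution $(h^j,u^j)$ exists on $[0,T_0]$ and $\K[h^j]\le M_0+2$.

These solutions converge to a Yudovich solution $(h,u)$ with the given data. The distance to the limit is $O(\nu_j^{\beta/3})$, and $\sup\K[h^j-h]\to0$.
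\end{proposition}

\begin{proof}
We use Proposition \ref{Papriori} with $\theta=\theta_*$ and $M=M_0+3$. We use Proposition \ref{Pstab} with a larger constant, provided by Lemma \ref{Lbasic}. Let $H_j=\nu_j^{-N\theta_*}$. Since $h_t$ is bounded, the solutions lie in the collar for a fixed time.

Take $j_0$ large. Then take $T_0\le T_1$ below that fixed time, with $CH_{j_0}T_0^{c_1}\le1$. By Proposition \ref{Papriori}, Lemma \ref{Lint} and continuity, the solution $j_0$ exists on $[0,T_0]$, and $\K[h^{j_0}]\le M_0+1$.

Let $\epsilon_j=CH_{j+1}\nu_j^{c_1\beta/12}$. We may assume that $\sum_{j\ge j_0}\epsilon_j\le1$. Suppose that the solution $j$ exists on $[0,T_0]$, with
\[
\K[h^j]\le M_0+1+\sum_{j_0\le i<j}\epsilon_i .
\]
Let $[0,T']\subset[0,T_0]$ be an interval on which the solution $j+1$ exists and $\K[h^{j+1}]\le M$. Proposition \ref{Papriori} bounds $\|h^j\|_*$, $\|h^{j+1}\|_*$ and $\|J\|_{L^2}$ by $CH_{j+1}$. So Proposition \ref{Pstab} applies, and the two solutions are at distance at most $\nu_j^{\beta/3}$.

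If $T'<4\nu_j^{\beta/12}$, the first part of Lemma \ref{Lint} gives $\K[h^{j+1}]\le M_0+\epsilon_j$. Otherwise the second part gives $\K[h^{j+1}-h^j]\le\epsilon_j$. In both cases $\K[h^{j+1}]\le M_0+2<M$. By continuity we can take $T'=T_0$, and the induction is complete.

Thus $h^j$ converges geometrically in the norm $\sup\K$, and $u^j$ converges geometrically in $L^2$. The velocities are bounded in $C^{7/8}$, so they converge geometrically in $C^{3/4}$. By \eqref{p1}, $\nabla p^j$ is bounded in $L^2$. The terms $\nu_j\nabla^\perp\om^j$ and $\nu_je^j$ tend to zero. Hence the limit solves the Euler equations, with $p\in L^\infty_tH^1$, $p|_\Gamma=\ka$ and bounded vorticity.

It remains to prove the regularity of the surface. We have $Z_\sigma<\infty$ for every $\sigma<2$. So Proposition \ref{Papriori} gives $|y^j|_1\le C_\theta\nu_j^{-\theta}$ for every $\theta>0$. By \eqref{htt}, $y^j$ converges geometrically in $L^2$. Its limit is $y=-\p_np$, because $\dv a^j$ is bounded in $L^2$. By interpolation, $y\in L^\infty_tH^\sigma$ for all $\sigma<1$.

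Also $\Delta p=-\tr A^2$ is bounded in every $L^q$, $q<\infty$. Regularity for the Neumann problem gives $\ka=p|_\Gamma\in L^\infty_tH^\sigma$ for all $\sigma<2$. That is, $h\in L^\infty_tH^{4-}$, where $H^{k-}$ denotes the intersection of the spaces $H^\sigma$ with $\sigma<k$.

Interpolating in time between this bound and $h_{tt}\in L^\infty_tH^{2/3}$ gives $h_t\in L^\infty_tH^{7/3-}$. Then \eqref{htt} gives $h_{tt}\in L^\infty_tH^{1-}$, and a second interpolation gives $h_t\in L^\infty_tH^{5/2-}$.
\end{proof}

\section{Uniqueness}

\begin{proposition}\label{Puniq}
A Yudovich state has a unique maximal Yudovich solution, defined on some interval $[0,T^*)$. It satisfies the last assertion of Theorem \ref{T2}.
\end{proposition}

\begin{proof}
Let $(\tilde h,\tilde u)$ be any Yudovich solution with the given data. For a short time it lies in the collar, and its $H^{7/2}$ norm is bounded. Apply Proposition \ref{Pstab} with $(h^j,u^j)$ as the first solution. This shows that $(\tilde h,\tilde u)$ is the limit of $(h^j,u^j)$ on a short interval. So two solutions which agree at one time agree shortly afterwards, and by continuity they agree wherever both exist.

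Suppose that $T^*<\infty$ and that the quantity in Theorem \ref{T2} stays bounded. The vorticity is transported by a measure-preserving flow, so its $L^q$ norms are conserved. The length of $\Gamma_t$ is bounded by the energy. Hence the curves $\Gamma_t$ form a precompact set in $C^2$. Finitely many collars cover them, with $|h|\le r_0/16$ and bounded $Z_{\sigma_*}$. Proposition \ref{Pchain} then extends the solution from any $t<T^*$ by a fixed amount of time. This is a contradiction.
\end{proof}

\section{Inviscid limit}

In this section a well-prepared family may carry stresses $g$, provided that for each $\theta>0$ they satisfy the conditions on $g$ in \eqref{A} when $\nu$ is small.

\begin{proposition}\label{Pstep}
Consider a family which is well prepared for a Yudovich state. There is $T_2>0$, depending only on the collar, on $Z_{\sigma_*}$ and on the bounds for $K(0)$ and $\|g\|_{L^\infty}$, such that the following holds. For small $\nu$ the solutions exist on $[0,T_2]$ and satisfy there all the bounds of Theorem \ref{T1}\,\textup{(ii)}. Their distance to the Yudovich solution is $O(\nu^{c'})$ for some $c'>0$, and $\sup\K[h^\nu-h]\to0$.
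\end{proposition}

\begin{proof}
After decreasing $c$, we may assume that $c\le2\beta$ and that the initial distance is at most $\nu^c$. Let $j=j(\nu)$ be the largest integer with $\nu_j\ge\nu^{c/(2\beta)}$. Then $\nu\le\nu_j$, and the initial distance between $(h^\nu,u^\nu)$ and $(h^j,u^j)$ is $O(\nu_j^{2\beta})$.

Let $M$ exceed both $M_0+3$ and $\K[h^\nu](0)+1$. Let $T_2$ be the minimum of $T_0$, of the corresponding $T_1$, and of a time during which $h^\nu$ must lie in the collar. Consider an interval $[0,T']\subset[0,T_2]$ on which $\K[h^\nu]\le M$.

Proposition \ref{Papriori} applies to both solutions with arbitrarily small $\theta$. So $\|J\|_{L^2}$, $\|h^\nu\|_*$ and $\|h^j\|_*$ are $O(\nu_j^{-\theta})$ for every $\theta>0$. By Proposition \ref{Pstab}, the two solutions are at distance at most $\nu_j^{\beta/3}$. As in the proof of Proposition \ref{Pchain}, Lemma \ref{Lint} gives
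\[
\K[h^\nu]\le\max\big(\K[h^\nu](0),\,M_0+2\big)+o(1)<M .
\]
So we can take $T'=T_2$. The bounds follow from Lemma \ref{Lbasic} and Proposition \ref{Papriori}. The convergence follows from Lemma \ref{Lint} and Proposition \ref{Pchain}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2}]
Let $T^*$ be given by Proposition \ref{Puniq}, and let $T<T^*$. The Euler solution on $[0,T]$ is covered by finitely many collars, with bounded $Z_{\sigma_*}$.

By Proposition \ref{Pstep}, a well-prepared family exists on $[0,T_2]$ and is again well prepared at time $T_2$. We check that the steps do not shrink when this is repeated. On each step $\K[h^\nu-h]\to0$, and the velocities converge in $C^{3/4}$. So the last three terms of $K$ converge to their Euler values, and $m^\nu\to m$ uniformly. By the maximum principle,
\[
\limsup_{\nu\to0}\|\om^\nu(t)\|_{L^\infty}\le\max\Big(\sup_\nu\|\om_0^\nu\|_{L^\infty},\ 2\sup_{[0,T]}\|m\|_{L^\infty}\Big).
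\]
Hence the bound for $K$ at the start of each step does not depend on the number of steps already taken. Finitely many steps reach $T$. This proves Theorem \ref{T1}\,(ii) and the rate in Theorem \ref{T2}.

Now assume that $\om_0^\nu\to\om_0$ in $L^2$. The vorticities $\om^\nu(t)1_{\Omega_t^\nu}$ are bounded and converge weakly to $\om(t)1_{\Omega_t}$. Summing \eqref{ens} over the steps, and using the conservation of enstrophy for the Euler flow, we get
\[
\|\om^\nu(t)\|^2+2\nu\int_0^t\|\nabla\om^\nu\|^2\longrightarrow\|\om_0\|^2=\|\om(t)\|^2 .
\]
By weak lower semicontinuity, the convergence is strong in $L^2$ and the dissipation tends to zero. The uniform bound then gives convergence in every $L^q$, $q<\infty$. With Proposition \ref{Puniq}, this proves Theorem \ref{T2}.

It remains to prove Theorem \ref{T1}\,(i). The Euler equations are reversible, so the Yudovich solution extends to an interval $[-t_1,0]$. Apply Lemma \ref{Ldata} to its state at time $-t_1$, with stresses which vanish for $t\ge0$. This family is well prepared, since $\sigma$ can be taken arbitrarily close to $2$. The time $T_2$ of Proposition \ref{Pstep} is bounded below as $t_1\to0$, so we can fix $t_1\le T_2$.

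At time $0$ these solutions are smooth and compatible with $g=0$. By Proposition \ref{Pstep} they form a well-prepared family for $(\Omega_0,u_0)$. Their vorticities converge in $L^2$ by the preceding argument, since \eqref{ens} also holds in the presence of $g$.
\end{proof}

\end{document}
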